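\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hodd}{H_{\mathrm{odd}}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Complete energy transfer for the hinged cubic plate]{Complete transfer of energy to high frequencies for the hinged cubic plate equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

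\begin{document}

\begin{abstract}
We construct small smooth solutions of the cubic plate equation on a hinged rectangle which move all but an arbitrarily small part of their energy to arbitrarily high frequencies. The transfer takes place on the first nonlinear time scale, for both signs of the nonlinearity, on every rectangle whose squared aspect ratio is rational. In particular, for every $s>2$, data that are arbitrarily small in $H^s\times H^{s-2}$ can become arbitrarily large, which is impossible for $s=2$. Unlike in the Schr\"odinger case, the nonlinear frequency shifts cannot be removed by a change of gauge. We compensate them by a single forced mode whose phase is locked by the conservation of the Hamiltonian.
\end{abstract}

\maketitle

\section{Introduction}

The cubic plate equation with hinged boundary conditions
\begin{equation}\label{eq:plate}
\partial_{tt}u+\Delta^2u+\kappa u^3=0\quad\text{in }\Omega,\qquad u=\Delta u=0\quad\text{on }\partial\Omega,\qquad \kappa=\pm1,
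\end{equation}
is a basic model for the nonlinear vibrations of a thin elastic plate. Here $u$ is real and $\Omega=(0,\pi)\times(0,\pi/\sqrt\mu)$ with $\mu>0$. For small solutions the conserved energy controls $U=(u,\partial_tu)$ in $H^2\times L^2$. It does not tell us at which frequencies the energy is located. Whether the energy of a Hamiltonian equation on a compact domain can travel to high frequencies, and make the higher Sobolev norms grow, is one of the problems raised by Bourgain \cite{Bou00}.

On their first nonlinear time scale, small solutions of \eqref{eq:plate} exchange energy mainly within quadruples of wave vectors that form a rectangle. The same is true for the cubic nonlinear Schr\"odinger equation (NLS). The difference lies in the nonlinear frequency shifts. If $S$ denotes the mean square amplitude, the shift of the mode $k$ is proportional to $S$ for NLS, and a change of gauge removes it. For the plate it is proportional to $S/|k|^2$. A rectangle with diagonals $\{k_1,k_3\}$ and $\{k_2,k_4\}$ is therefore detuned by a multiple of
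\begin{equation}\label{eq:detuning}
S\,\big(|k_1|^{-2}+|k_3|^{-2}-|k_2|^{-2}-|k_4|^{-2}\big).
\end{equation}
Since $|k_1|^2+|k_3|^2=|k_2|^2+|k_4|^2$, this vanishes only if $\{|k_1|,|k_3|\}=\{|k_2|,|k_4|\}$, that is, only if the exchange does not change the size of the frequencies. The known results reflect this difference.

\emph{Cascades for Schr\"odinger equations:} Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} arranged rectangles in generations and obtained solutions of NLS on $\mathbb T^2$ which start arbitrarily small in $H^s$, $s>1$, and become arbitrarily large. Estimates of the transfer time are given in \cite{GK15}, and irrational tori are treated in \cite{GG22}. Recently, Chen \cite{Chen26} constructed solutions whose $H^s$ norm tends to infinity. In his construction a tree of rectangles shares one vertex, at which a harmonic of a one-dimensional background solution oscillates with a tuned frequency. That background is described through the integrability of NLS on the circle.

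\emph{Exchanges of energy for beams and plates:} Quasi-periodic solutions and long-time bounds for periodic problems are established in \cite{EGK16,GZ17} and \cite{BFGI}, respectively. Exchanges between a few modes of a beam are studied in \cite{BBFG,GaGa}. Closest to our problem is the work of Giuliani, Guardia, Martin and Pasquali \cite{GGMP}. They construct chaotic exchanges of energy for the periodic version of \eqref{eq:plate}, among modes of almost equal modulus, so that no growth of Sobolev norms results. In \cite[Section 1.2]{GGMP} they explain why the method of \cite{CKSTT} does not carry over, and they leave the growth question open. A different mechanism, based on non-convex resonant Hamiltonians, is used in \cite{Giu21} for equations which are chosen according to the desired growth.\\

We show that the hinged plate admits a \emph{complete} transfer of energy. Let $\mu$ be rational, $R\ge1$ and $0<\theta<1$. We find data $U_0$, with spectrum in a ball $|k|\le N$, and a time $T_*$ such that for all small $\eps$ the solution starting from $\eps U_0$ satisfies
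\[
\big(\text{energy in }|k|>RN\text{ at time }T_*\eps^{-2}\big)\ \ge\ (1-\theta)\,\big(\text{initial energy}\big),
\]
see Theorem \ref{thm:transfer}. The proof has three steps.
\begin{itemize}
\item[1.] We filter out the linear oscillations and integrate the non-resonant phases in Duhamel's formula. This leads to a finite-dimensional resonant system.
\item[2.] We choose a set of modes in which rectangles share one low mode, the \emph{pump}. Along these rectangles a wave climbs to high frequencies by absorbing other waves, one after the other. We arrange that all steps have the same detuning and remove it by a second, nonlinear, change of phases. If the pump oscillates at the matching frequency, what remains is a chain of three-wave interactions.
\item[3.] We keep the pump at that frequency by means of two auxiliary groups of low modes. A \emph{driver} gives the pump its amplitude. A weakly coupled \emph{reservoir} locks its phase and takes up the wave action which the cascade deposits in it. Both carry a negligible part of the energy.
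\end{itemize}
The use of generically placed rectangles and the final scaling argument go back to \cite{CKSTT}. A common vertex with a tuned frequency, which turns rectangles into three-wave interactions, also appears in \cite{Chen26}. The main new ingredient is the locking mechanism of the third step. It needs no integrable background. It uses instead that, for hinged boundary conditions, the action-dependent part of the resonant Hamiltonian is convex.

In summary, we obtain solutions of \eqref{eq:plate} which
\begin{itemize}
\item[$\circ$] move an arbitrarily large fraction of their energy to arbitrarily high frequencies, on the shortest possible time scale $\eps^{-2}$ (Theorem \ref{thm:transfer});
\item[$\circ$] grow from arbitrarily small to arbitrarily large size in $H^s\times H^{s-2}$, for any given $s$ above the energy level $s=2$ (Theorem \ref{thm:growth}), for rational $\mu$ and also for a residual set of $\mu$ (Corollary \ref{cor:generic});
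\item[$\circ$] extend to periodic solutions, so that they also answer the question of \cite{GGMP} for the beam equation (Remark \ref{rem:torus}).
\end{itemize}
The data depend on $R$ and $\theta$. We do not estimate $T_*$, and we do not construct a single solution with unbounded norms.

Section \ref{sec:twist} reduces \eqref{eq:plate} to its resonant system. The set of modes is built in Section \ref{sec:set}, and the cascade in Section \ref{sec:cascade}.

\section{Twisted variables for the hinged plate}\label{sec:twist}

We extend $u$ to a function which is odd in $x_1$ and in $x_2$, with periods $2\pi$ and $2\pi/\sqrt\mu$. Smooth solutions with these symmetries satisfy the boundary conditions in \eqref{eq:plate}. Their spectrum lies in the lattice
\[
\Gamma=\Z\times\sqrt\mu\,\Z
\]
and avoids the coordinate axes. Let $\Hodd^s$ be the Sobolev space of complex functions with these symmetries, and set
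\[
\|v\|_s^2=\sum_{k\in\Gamma}|k|^{2s}|\hat v_k|^2,\qquad \|U\|_s^2=\|u\|_s^2+\|\partial_tu\|_{s-2}^2 .
\]
We write $\Pi_{>N}$ for the projection on the modes $|k|>N$. The conserved energy is $\frac12\|U\|_2^2$ plus the mean of $\frac\kappa4u^4$. For small solutions it therefore equals $\frac12\|U\|_2^2\,(1+\cO(\|U\|_2^2))$.

The operator $A=-\Delta$ is invertible on $\Hodd^s$. With $\psi=\frac12(u+iA^{-1}\partial_tu)$ we have $u=\psi+\overline\psi$, and \eqref{eq:plate} becomes
\begin{equation}\label{eq:psi}
i\partial_t\psi=A\psi+\tfrac\kappa2A^{-1}(\psi+\overline\psi)^3 .
\end{equation}
As $u$ and $\partial_tu$ are real,
\begin{equation}\label{eq:norms}
\|U\|_s=2\|\psi\|_s,\qquad\|\Pi_{>N}U\|_s=2\|\Pi_{>N}\psi\|_s .
\end{equation}
Equation \eqref{eq:psi} is locally well-posed in $\Hodd^2$. By the usual product estimates, smooth solutions stay smooth as long as this norm is bounded.

For solutions of size $\eps$ we pass to the twisted variable $\psi_*=\eps^{-1}\e^{itA}\psi$, which solves
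\begin{equation}\label{eq:twisted}
i\partial_t\psi_*=\eps^2\cF(t,\psi_*),\qquad \cF(t,v)=\tfrac\kappa2A^{-1}\e^{itA}\big(\e^{-itA}v+\e^{itA}\overline v\big)^3 .
\end{equation}
This formulation and the exact integration of its phases are standard in averaging theory; see \cite{BFS} for the Klein--Gordon equation. The map $\cF(t,\cdot)$ is bounded and Lipschitz on bounded subsets of $\Hodd^2$, uniformly in $t$.

\begin{defn}[Admissible sets]\label{def:adm}
A finite set $\Lambda\subset\Gamma$ is \emph{admissible} if it avoids the axes, is invariant under the reflections in both axes, and for all $k_1,k_2,k_3\in\Lambda$
\begin{itemize}
\item[(i)] $(k_1-k_2)\cdot(k_3-k_2)=0$ implies $k_1-k_2+k_3\in\Lambda$;
\item[(ii)] $|k_1+k_2+k_3|^2\ne|k_1|^2+|k_2|^2+|k_3|^2$ and $|k_1-k_2+k_3|^2\ne|k_2|^2-|k_1|^2-|k_3|^2$.
\end{itemize}
\end{defn}

The \emph{resonant system} on an admissible set is
\begin{equation}\label{eq:res}
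i|k|^2\dot b_k=\sum_{\substack{k_1,k_2,k_3\in\Lambda,\ k_1-k_2+k_3=k\\ (k_1-k_2)\cdot(k_3-k_2)=0}}b_{k_1}\overline b_{k_2}b_{k_3},\qquad k\in\Lambda .
\end{equation}
We call a solution \emph{odd} if $b_k$ changes sign under both reflections.

\begin{lem}[Approximation by the resonant system]\label{lem:avg}
Let $b$ be an odd solution of \eqref{eq:res} on $[0,T]$. Set
\[
v(t)=\sum_{k\in\Lambda}b_k\big(\tfrac32\eps^2t\big)\e^{ik\cdot x}
\]
if $\kappa=1$, and replace $b_k$ by $\overline b_k$ if $\kappa=-1$. Then for small $\eps$ the solution of \eqref{eq:twisted} with $\psi_*(0)=v(0)$ exists for $0\le t\le\frac23T\eps^{-2}$ and satisfies there
\[
\|\psi_*(t)-v(t)\|_2\le C\eps^2,
\]
with $C$ independent of $\eps$.
\end{lem}

\begin{proof}
For odd $v$ with spectrum in $\Lambda$ we can write $\cF(t,v)=\sum_\omega\e^{i\omega t}\cF_\omega(v)$ as a finite sum with cubic coefficients $\cF_\omega(v)\in\Hodd^2$. The terms of type $v^3$ and $v\overline v^2$ have $\omega\neq0$ by (ii), and those of type $\overline v^3$ have $\omega>0$. The terms of type $v^2\overline v$ carry the factor $3$ and have
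\[
\omega=|k_1-k_2+k_3|^2-|k_1|^2+|k_2|^2-|k_3|^2=2(k_1-k_2)\cdot(k_3-k_2).
\]
By (i) and \eqref{eq:res} we thus have $i\partial_tv=\eps^2\cF_0(v)$. Duhamel's formula gives
\[
\psi_*(t)-v(t)=-i\eps^2\int_0^t\big(\cF(t',\psi_*)-\cF(t',v)\big)\dd t'-i\eps^2\sum_{\omega\ne0}\int_0^t\e^{i\omega t'}\cF_\omega(v)\,\dd t' .
\]
In the last integrals we integrate the phase and differentiate $\cF_\omega(v)$. As $\partial_tv=\cO(\eps^2)$ and $t=\cO(\eps^{-2})$, they are bounded uniformly in $\eps$. Gronwall's lemma yields the estimate as long as $\|\psi_*-v\|_2\le1$, hence on the whole interval.
\end{proof}

\section{A set of modes with prescribed resonances}\label{sec:set}

In this section we reduce \eqref{eq:res} to a model in which only a chosen family of rectangles interacts. We assume that $\mu$ is rational and identify $\R^2$ with $\mathbb C$. Then $\K=\Q+i\sqrt\mu\,\Q$ is a dense subfield of $\mathbb C$.

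\subsection{Construction}

\begin{defn}[Configurations]\label{def:conf}
A \emph{configuration} $\cC$ consists of a vertex $P$, called the \emph{pump}, a finite rooted forest whose vertices are called \emph{carriers}, and one further vertex, a \emph{helper}, for each carrier which is not a root.

Let $K$ be a carrier with children $K_1,\dots,K_d$, and let $J_1,\dots,J_d$ be the helpers of these children. The pairs
\[
(P,K),\ (J_1,K_1),\ \dots,\ (J_d,K_d)
\]
are the \emph{rungs} of the \emph{ladder} of $K$. We denote by $\cR$ the set of all pairs of distinct rungs of a common ladder.

A \emph{placement} assigns to every vertex a point of $\mathbb C$, denoted by the same letter, such that in every ladder
\begin{equation}\label{eq:ladder}
J_m=P+it_m(K-P),\qquad K_m=K+it_m(K-P)\qquad\text{with }t_m\in\R .
\end{equation}
The \emph{weight} of a vertex $V$ is $w_V=|V|^2$.
\end{defn}

A placement need not be injective. It is determined by $P$, the roots and the numbers $t_m$, and it depends continuously on them. Two rungs $(J,K)$ and $(J',K')$ of a ladder span a rectangle with diagonals $\{K,J'\}$ and $\{K',J\}$. In particular,
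\begin{equation}\label{eq:pyth}
w_K+w_{J'}=w_{K'}+w_J .
\end{equation}
For positive weights, the \emph{model system} of the configuration is
\begin{equation}\label{eq:model}
iw_V\dot b_V=\frac{\partial\cH}{\partial\overline b_V},\qquad V\in\cC,
\end{equation}
where
\begin{equation}\label{eq:ham}
\cH=4S^2+\frac12\sum_{V}|b_V|^4+4\sum_{\cR}\Re\big(b_Kb_{J'}\overline b_{K'}\overline b_J\big),\qquad S=\sum_V|b_V|^2 .
\end{equation}
It conserves $\cH$ and $\sum_Vw_V|b_V|^2$, so its solutions are global.

\subsection{Resonance analysis}\label{sec:resan}

We first remove all unwanted right angles from a placement. Right triangles are always understood to have three distinct vertices.

\begin{lem}[Generic placements]\label{lem:generic}
Every placement can be approximated by injective placements in $\K$ in which every right triangle consists of three vertices of a rectangle in $\cR$.
\end{lem}

\begin{proof}
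We place the vertices successively, with parameters as close as we like to the given ones. For the points placed so far we maintain two properties:
\begin{itemize}
\item[(G1)] every right triangle consists of three vertices of an already placed rectangle in $\cR$;
\item[(G2)] no line through $P$ and a carrier contains a third point.
\end{itemize}
First we choose $P$ and the roots in $\K$, one after the other. Avoiding finitely many lines and circles, we create no right triangle and no three collinear points.

Now let $K$ be a placed carrier whose ladder is not yet placed. We use the coordinates $(\xi,\xi')$ of the point $P+(\xi+i\xi')(K-P)$. They preserve angles, and
\[
P=(0,0),\qquad K=(1,0),\qquad J_m=(0,t_m),\qquad K_m=(1,t_m).
\]
The only old points on the line $\xi'=0$ are $P$ and $K$, by (G2). The same holds for the two lines $\xi=0$ and $\xi=1$. Otherwise $PK$ would be a leg of a right triangle and, by (G1), a side of a placed rectangle. But such sides join $P$ only to helpers and to carriers whose ladder has been placed.

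\emph{Property (G1):} Take three distinct vertices $V_m=(\xi_m,\xi_m')$, $m=1,2,3$, at least one of them new. Suppose that the polynomial
\[
(\xi_1-\xi_2)(\xi_3-\xi_2)+(\xi_1'-\xi_2')(\xi_3'-\xi_2')
\]
in $(t_1,\dots,t_d)$ vanishes identically. The first product is constant, hence so is the second. At most two vertices share a variable ordinate, so one factor of the second product is not constant. The other factor then vanishes identically. Say that $\xi_1'-\xi_2'$ is not constant and $\xi_3'\equiv\xi_2'$. Then $\xi_3\ne\xi_2$, and therefore $\xi_1=\xi_2$. One of $V_1,V_2$ is new, so both lie on $\xi=0$ or both on $\xi=1$, and thus they belong to the ladder of $K$. Finally $\xi_3'\equiv\xi_2'$ forces $V_3$ to be the other end of the rung of $V_2$. So the triangle lies in a rectangle of $\cR$. All other right angles are avoided outside the zero set of a nonzero polynomial in $(t_1,\dots,t_d)$.

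\emph{Property (G2):} We take the $t_m$ distinct and nonzero. A line through $P$ and an old carrier differs from the lines $\xi=0$ and $\xi=1$, so it excludes only finitely many values of each $t_m$. The line through $P$ and $K_m$ has slope $t_m$. It contains no other new point, and it contains an old point other than $P$ for only finitely many values of $t_m$.

The permitted parameters thus contain an open dense subset of $\R^d$. We choose them in $(\sqrt\mu\,\Q)^d$, so that the new points lie in $\K$.
\end{proof}

Next we take the boundary conditions into account. For $V=(\xi,\xi')$ in the standard coordinates and signs $e,e'=\pm1$, we write $V^{e,e'}=(e\xi,e'\xi')$ for the mirror images of $V$.

\begin{prop}[Realization of the model system]\label{prop:real}
Fix a placement of $\cC$ with positive weights. Then there are a placement with arbitrarily close weights and an integer $L\ge1$ such that
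\[
\Lambda=\{LV^{e,e'}:\ V\in\cC,\ e,e'=\pm1\}
\]
is admissible and has $4|\cC|$ elements. If $(b_V)$ solves \eqref{eq:model} with the new weights, then
\begin{equation}\label{eq:lift}
b_{LV^{e,e'}}(t)=ee'\,b_V(t/L^2)
\end{equation}
is an odd solution of \eqref{eq:res}.
\end{prop}

\begin{proof}
\emph{1. Choice of the placement:} Apply Lemma \ref{lem:generic}. The numbers $\zeta/\overline\zeta$ with $\zeta\in\K\setminus\{0\}$ are dense in the unit circle. After multiplying the placement by one of them, we may assume that distinct vertices have distinct abscissae and distinct ordinates. Then we translate the placement by a small vector $(\tau,\tau')\in\Q\times\sqrt\mu\,\Q$, to be chosen outside the zero set of a nonzero polynomial. In particular, we may require that all mirror images are distinct and off the axes.

\emph{2. Right angles:} Let $V_m=(\xi_m,\xi_m')$, $m=1,2,3$, be vertices before the translation, and let
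\[
k_m=\big(e_m(\xi_m+\tau),\,e_m'(\xi_m'+\tau')\big),\qquad k_1\ne k_2\ne k_3 .
\]
Then $(k_1-k_2)\cdot(k_3-k_2)=D_1D_3+D_1'D_3'$, where $D_m=e_m(\xi_m+\tau)-e_2(\xi_2+\tau)$ and $D_m'$ is the analogous function of $\tau'$. The factor $D_m$ is constant if and only if $e_m=e_2$. It vanishes identically if and only if, in addition, $V_m=V_2$. The same holds for $D'_m$.

Suppose that the scalar product vanishes for all $(\tau,\tau')$. Then both $D_1D_3$ and $D_1'D_3'$ are constant. If $V_1\ne V_2\ne V_3$, no factor vanishes identically. Hence all four factors are constant, and the three points carry the same signs. If $V_1=V_2$, then $D_1$ or $D_1'$ is not constant, because $k_1\neq k_2$. Its partner vanishes identically, so $V_3=V_2$. The case $V_3=V_2$ is symmetric.

For generic $(\tau,\tau')$, every right triangle therefore lies in a mirror image of a rectangle of $\cR$, or among the four images of one vertex. This gives (i) in Definition \ref{def:adm}.

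\emph{3. Other resonances:} In the two conditions (ii), the difference of the two sides is a polynomial in $(\tau,\tau')$. Its coefficient of $\tau^2$ is $(e_1+e_2+e_3)^2-3$, respectively $(e_1-e_2+e_3)^2+1$. Neither vanishes, so (ii) holds generically. We now fix $(\tau,\tau')$ and let $L$ be a common denominator, so that $\Lambda\subset\Gamma$.

\emph{4. The equations:} Insert \eqref{eq:lift} into \eqref{eq:res} at $k=LV$. The terms with $k_1=k_2$ or $k_3=k_2$ give $(8S-|b_V|^2)b_V$. Every rectangle through $k$ contributes two equal terms. The rectangle formed by the four images of $V$ gives $2|b_V|^2b_V$. The rectangles of $\cR$ give the derivative of the last sum in \eqref{eq:ham}. The total is $\partial\cH/\partial\overline b_V$. The equations at the other images follow by symmetry.
\end{proof}

\section{A complete energy cascade}\label{sec:cascade}

In this section we construct a solution of the model system which transfers almost all of its energy $\sum_Vw_V^2|b_V|^2$, and we deduce the results for \eqref{eq:plate}.

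\subsection{Construction}

\subsubsection{A preliminary lemma on three-wave chains}

The cascade will be described by the real system
\begin{equation}\label{eq:chain}
\begin{aligned}
a_j'&=g_ja_{j-1}z_j-g_{j+1}a_{j+1}z_{j+1},&&0\le j\le n,\\
z_j'&=-g_ja_{j-1}a_j,&&1\le j\le n,
\end{aligned}
\end{equation}
in which terms with an index out of range are omitted. The initial values are
\begin{equation}\label{eq:chain0}
a_0=z_1=\dots=z_n=1,\qquad a_1=\dots=a_n=0 .
\end{equation}
Differentiation shows that
\begin{equation}\label{eq:MR}
\sum_{m=0}^na_m^2=1,\qquad z_j^2=\sum_{m<j}a_m^2 .
\end{equation}
Moreover $(a_0-z_1)'=g_1a_1(a_0-z_1)$. Hence $z_1=a_0$ and $a_0'=-g_1a_1a_0$, so that $a_0$ stays positive.

\begin{lem}[Transfer along a chain]\label{lem:chain}
Fix $\hat g_1,\dots,\hat g_n>0$ and $0<\theta<1$. Then there are positive integers $d_1,\dots,d_{n-1}$ and a time $T>0$ such that the solution of \eqref{eq:chain}--\eqref{eq:chain0} with
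\[
g_j=\hat g_j\,(d_1\cdots d_{j-1})^{-1/2}
\]
satisfies $a_n(T)^2>1-\theta$.
\end{lem}

\begin{proof}
We argue by induction on $n$. For $n=1$ we have $a_1(t)=\tanh(g_1t)$.

Let $n\ge2$. The induction hypothesis for $\hat g_2,\dots,\hat g_n$ gives integers $d_2,\dots,d_{n-1}$, couplings $g_2,\dots,g_n$ and a solution $(\tilde a_1,\dots,\tilde a_n;\tilde z_2,\dots,\tilde z_n)$ of the shorter chain with $\tilde a_n(\tilde T)^2>1-\theta$. On $[0,\tilde T]$ we have $\tilde a_1=\tilde z_2\ge2m$ for some $m>0$. After a rescaling of time, we may keep $g_2,\dots,g_n$ fixed and take $g_1=\hat g_1\sqrt{d_1}$. We let $d_1\to\infty$.

Consider the full chain on an initial part of $[0,\tilde T]$ on which $z_2\ge m$. By \eqref{eq:MR} we can write $a_0=z_2\cos\vartheta$ and $a_1=z_2\sin\vartheta$, with $|\vartheta|<\pi/2$ and $\vartheta(0)=0$. If $g_1m\ge2g_2$, then
\[
\vartheta'=(g_1z_2-g_2a_2)\cos\vartheta\ge\tfrac12g_1m\cos\vartheta .
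\]
Thus $\vartheta$ increases, and
\[
\int|z_2-a_1|\,\dd t\le\int\cos\vartheta\,\dd t\le\frac{\pi}{g_1m}.
\]
The vector $(z_2,a_2,\dots,a_n;z_2,\dots,z_n)$ has the initial values of the shorter chain. It satisfies the equations of that chain up to errors bounded by $g_2|z_2-a_1|$. By Gronwall's lemma it stays within $\cO(1/g_1)$ of $(\tilde a;\tilde z)$. For large $d_1$, the bound $z_2\ge m$ therefore persists up to $\tilde T$, and $a_n(\tilde T)^2>1-\theta$.
\end{proof}

\subsubsection{Cascade, driver and reservoir}\label{sec:design}

Fix $n\ge1$ and $0<\theta<1$. For a large integer $\ell$ we set
\[
\eta=\ell^{-1},\qquad\sigma=\eta^3,\qquad\rho=10^{-2}.
\]
The pump is $P=1$ and has weight one. The forest has three parts.

\emph{1.) The cascade:} Set $x_0=2/\sigma$ and define $y_j,x_j$ for $1\le j\le n$ by
\begin{equation}\label{eq:weights}
x_j=x_{j-1}+y_j-1,\qquad\frac1{x_{j-1}}+\frac1{y_j}-\frac1{x_j}=\sigma,\qquad\frac1\sigma<y_j<\frac2\sigma .
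\end{equation}
Such a $y_j$ exists. Indeed, as $x_{j-1}\ge2/\sigma$, the left-hand side of the second equation is larger than $\sigma$ at $y_j=1/\sigma$ and smaller than $\sigma$ at $y_j=2/\sigma$. For $\sigma\le\frac12$ we obtain
\begin{equation}\label{eq:xn}
2+\tfrac j2\le\sigma x_j\le2+2j .
\end{equation}
We restrict $\ell$ to a sequence, tending to infinity, along which
\[
(\sigma^3x_{j-1}x_jy_j)^{-1/2}\longrightarrow\hat g_j>0,\qquad1\le j\le n .
\]
Lemma \ref{lem:chain} provides $d_1,\dots,d_{n-1}$ and $T$, and we put $d_n=1$. From now on, constants may depend on these numbers but not on $\ell$.

The cascade has $M_0=\ell^{15}$ roots of weight $x_0$. Each carrier of level $j-1<n$ has $d_j$ children of weight $x_j$, whose helpers have weight $y_j$. Level $j$ thus has $M_j=d_jM_{j-1}$ carriers. These weights come from a placement: put the roots at $\sqrt{x_0}$ and choose $t_m$ in \eqref{eq:ladder} such that $|J_m|^2=y_j$. This is possible because $y_j>|P|^2$, and then $|K_m|^2=x_j$ by \eqref{eq:pyth}.

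\emph{2.) The driver:} Define $S_0$ and $B$ by
\begin{equation}\label{eq:S0}
8S_0(1-\sigma)=\frac2\rho-\rho^2,\qquad B=8S_0+1-2\rho .
\end{equation}
For large $\ell$ we have $24<S_0<26$. The function $\varphi(v)=\frac2v-\frac1{2v-1}$ satisfies $\varphi(\frac23)=0$ and $\varphi(1)=1$. Hence there are $v,\tilde v\in(\frac23,1)$ with
\begin{equation}\label{eq:v}
B\varphi(v)=8S_0\sigma,\qquad\varphi(\tilde v)=\sigma .
\end{equation}
The driver consists of one root with one child. The root and the helper have weight $v$, and the child has weight $v_0=2v-1$. To place it, take the root $\chi+i(1-\chi)$ with $\chi^2+(1-\chi)^2=v$, and $t_1=1$. The helper is then the complex conjugate of the root.

\emph{3.) The reservoir:} It consists of $M_*=\ell^{28}$ copies of the driver, with $v$ and $v_0$ replaced by $\tilde v$ and $\tilde v_0=2\tilde v-1$.

\subsubsection{The symmetric system}

We look for solutions of \eqref{eq:model} with the following values of $b_V$:
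\begin{itemize}
\item[$\circ$] $p$ at the pump;
\item[$\circ$] $M_j^{-1/2}\alpha_j$ at the carriers, and $M_j^{-1/2}\beta_j$ at the helpers, of level $j$ of the cascade;
\item[$\circ$] $f$ at the root and the helper of the driver, and $f_0$ at its child;
\item[$\circ$] $M_*^{-1/2}r$ at the roots and helpers of the reservoir, and $M_*^{-1/2}r_0$ at its children.
\end{itemize}
This subspace is invariant. On it we have
\[
S=|p|^2+|f_0|^2+2|f|^2+S_{\mathrm w},\qquad S_{\mathrm w}=|r_0|^2+2|r|^2+\sum_j|\alpha_j|^2+\sum_j|\beta_j|^2,
\]
and \eqref{eq:model} reads
\begin{equation}\label{eq:sym}
\begin{aligned}
ix_j\dot\alpha_j&=(8S+\nu_j)\alpha_j+2M_{j-1}^{-1/2}\alpha_{j-1}\beta_j\overline p+2M_j^{-1/2}\alpha_{j+1}\overline\beta_{j+1}p,\\
iy_j\dot\beta_j&=(8S+\nu_j')\beta_j+2M_{j-1}^{-1/2}\alpha_j\overline\alpha_{j-1}p,\\
iv\dot f&=(8S+|f|^2)f+2f_0\overline fp,\\
iv_0\dot f_0&=(8S+|f_0|^2)f_0+2f^2\overline p,\\
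i\tilde v\dot r&=(8S+M_*^{-1}|r|^2)r+2M_*^{-1/2}r_0\overline rp,\\
i\tilde v_0\dot r_0&=(8S+M_*^{-1}|r_0|^2)r_0+2M_*^{-1/2}r^2\overline p,\\
i\dot p&=(8S+|p|^2)p+2f^2\overline f_0+2M_*^{-1/2}r^2\overline r_0+2\sum_{j=1}^nM_{j-1}^{-1/2}\alpha_{j-1}\beta_j\overline\alpha_j .
\end{aligned}
\end{equation}
The real numbers $\nu_j,\nu'_j$ collect the self-interactions and the rectangles which do not contain the pump. We have $\nu_0=|\alpha_0|^2/M_0$ and, for $j\geq1$,
\[
\nu_j=\frac{|\alpha_j|^2+2(d_j-1)|\beta_j|^2}{M_j},\qquad\nu_j'=\frac{|\beta_j|^2+2(d_j-1)|\alpha_j|^2}{M_j}.
\]
As initial values we take
\begin{equation}\label{eq:init}
p=-\rho,\quad f=f_0=1,\quad r=r_0=\gamma,\quad\alpha_0=\frac\eta{\sqrt{x_0}},\quad\alpha_j=0,\quad\beta_j=-\frac{i\eta}{\sqrt{y_j}}\quad(j\ge1),
\end{equation}
where $\gamma>0$ is determined by $S(0)=S_0$. For large $\ell$ we have $1\le\gamma\le3$. All weights exceed $\frac13$, and the conserved quantity $\sum_Vw_V|b_V|^2$ is at most $S_0+(n+1)\eta^2$. Hence all unknowns in \eqref{eq:sym} are bounded, uniformly in $t$ and $\ell$.

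We now remove the shifts $8S/w_V$. With $\Theta(t)=\int_0^t8S\,\dd t'$, define $a_j$, $z_j$ and $q$ by
\begin{equation}\label{eq:twist2}
\alpha_j=\frac\eta{\sqrt{x_j}}\e^{-i\Theta/x_j}a_j,\qquad\beta_j=-\frac{i\eta}{\sqrt{y_j}}\e^{-i\Theta/y_j}z_j,\qquad p=-\rho\,\e^{-i\sigma\Theta}q .
\end{equation}
By \eqref{eq:weights} the phase $\Theta$ cancels exactly in the first two equations of \eqref{eq:sym}. They become
\begin{equation}\label{eq:az}
\begin{aligned}
\dot a_j&=\lambda\big(g_j^\ell a_{j-1}z_j\overline q-g_{j+1}^\ell a_{j+1}\overline z_{j+1}q\big)-i\nu_ja_j/x_j,\\
\dot z_j&=-\lambda g_j^\ell\,\overline a_{j-1}a_jq-i\nu_j'z_j/y_j,
\end{aligned}
\end{equation}
with the initial values \eqref{eq:chain0}, where
\[
\lambda=2\rho\eta\sigma^{3/2}M_0^{-1/2}=2\rho\eta^{13},\qquad g_j^\ell=\Big(\frac{M_0}{M_{j-1}}\Big)^{1/2}(\sigma^3x_{j-1}x_jy_j)^{-1/2}.
\]
As $\ell\to\infty$, the $g_j^\ell$ converge to the couplings $g_j$ of Lemma \ref{lem:chain}. As in \eqref{eq:MR}, we have $\sum_j|a_j|^2=1$ and $|z_j|^2=\sum_{m<j}|a_m|^2$. In particular,
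\begin{equation}\label{eq:small}
|\alpha_j|+|\beta_j|\le2\eta^{5/2},\qquad|\nu_j|+|\nu_j'|\le C\eta^{15}.
\end{equation}

\subsection{Convergence analysis}\label{sec:conv}

System \eqref{eq:az} is close to the chain \eqref{eq:chain} provided that $q$ stays close to its initial value $1$. The next lemma shows that it does so during the whole transfer.

\begin{lem}[Phase locking of the pump]\label{lem:lock}
For large $\ell$ the solution of \eqref{eq:sym} with initial values \eqref{eq:init} satisfies
\[
|q(t)-1|\le C\eta^{1/2}\qquad\text{for }0\le t\le T/\lambda,
\]
with $C$ independent of $\ell$.
\end{lem}

\begin{proof}
We write $[h]=h(t)-h(0)$ for the increment of a function $h$, and set
\[
X=|p|^2,\qquad Y=|f_0|^2,\qquad Z=|f|^2 .
\]

\emph{1. Conservation laws:} A rectangle through the pump, with parent $K$, helper $J$ and child $K'$, contributes one and the same flux to $\frac{\dd}{\dd t}(w_V|b_V|^2)$ at its four vertices. The sign is $+$ at $P$ and $K'$, and $-$ at $K$ and $J$. The other terms in \eqref{eq:sym} do not change the moduli. In the cascade and in the reservoir we have $w_K^{-1}+w_J^{-1}-w_{K'}^{-1}=\sigma$, by \eqref{eq:weights} and \eqref{eq:v}. Therefore $v_0Y+vZ$ and $S_{\mathrm w}+\sigma(X-v_0Y)$ are constant, and so
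\begin{equation}\label{eq:cons}
v_0[Y]+v[Z]=0,\qquad[S]=(1-\sigma)[X]+(1+\sigma v_0)[Y]+2[Z].
\end{equation}
By \eqref{eq:small}, the cubic terms $M_{j-1}^{-1/2}\alpha_{j-1}\beta_j\overline\alpha_j$ are $\cO(\eta^{15})$. The quartic terms of the cascade and of the reservoir are $\cO(M_0^{-1})=\cO(\eta^{15})$ as well. Hence
\[
\cH=\cH_0+4\eta^{14}\Re(r^2\overline r_0\overline p)+\cO(\eta^{15}),\qquad\cH_0=4S^2+\tfrac12(X^2+Y^2)+Z^2+4\Re(f^2\overline f_0\overline p).
\]
The conservation of $\cH$ thus gives
\begin{equation}\label{eq:Hcons}
[\cH_0]+4\eta^{14}\big[\Re(r^2\overline r_0\overline p)\big]=\cO(\eta^{15}).
\end{equation}

\emph{2. Convexity:} We have $\cH_0\ge4S^2+F(X,Y,Z)$, with equality at $t=0$, where
\[
F=\tfrac12(X^2+Y^2)+Z^2-4Z\sqrt{XY}.
\]
At the initial point $(\rho^2,1,1)$,
\[
\nabla F=\begin{pmatrix}\rho^2-2/\rho\\1-2\rho\\2-4\rho\end{pmatrix},\qquad
\nabla^2F=\begin{pmatrix}1+\rho^{-3}&-1/\rho&-2/\rho\\-1/\rho&1+\rho&-2\rho\\-2/\rho&-2\rho&2\end{pmatrix}.
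\]
After multiplication of its first row and first column by $\rho^{3/2}=10^{-3}$, the Hessian is strictly diagonally dominant. So it is positive definite. We also have $[4S^2]\ge8S_0[S]$. As long as $(X,Y,Z)$ stays in a fixed small ball around $(\rho^2,1,1)$, it follows that
\[
[\cH_0]\ge8S_0[S]+\nabla F(\rho^2,1,1)\cdot([X],[Y],[Z])+c\,\big([X]^2+[Y]^2+[Z]^2\big),
\]
where the ball and $c>0$ do not depend on $\ell$.

The linear terms cancel. Indeed, insert \eqref{eq:cons}. The coefficient of $[X]$ vanishes by \eqref{eq:S0}, and what remains is
\[
(B+8S_0\sigma v_0)[Y]+2B[Z]=v_0[Y]\,\big(8S_0\sigma-B\varphi(v)\big)=0
\]
by \eqref{eq:v}. On the other hand, \eqref{eq:Hcons} gives $[\cH_0]\le C\eta^{14}$. For large $\ell$ the point $(X,Y,Z)$ therefore never leaves the ball, and for all $t\ge0$
\begin{equation}\label{eq:modulus}
[\cH_0]\ge0,\qquad|q|^2=X/\rho^2=1+\cO(\eta^7).
\end{equation}

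\emph{3. The reservoir:} By \eqref{eq:sym}, the functions $\e^{i\Theta/\tilde v}r$ and $\e^{i\Theta/\tilde v_0}r_0$ have derivatives of size $\cO(\eta^{14})$. For $t\le T/\lambda=\cO(\eta^{-13})$ both are thus equal to $\gamma+\cO(\eta)$. Since $2/\tilde v-1/\tilde v_0=\sigma$, we conclude from \eqref{eq:twist2} that
\[
r^2\overline r_0\overline p=-\rho\gamma^3\,\overline q+\cO(\eta).
\]
We insert this into \eqref{eq:Hcons} and use $[\cH_0]\ge0$. This yields $1-\Re q\le C\eta$. Together with \eqref{eq:modulus} we obtain
\[
|q-1|^2=|q|^2-1+2(1-\Re q)\le C\eta .\qedhere
\]
\end{proof}

\begin{prop}[Transfer in the model system]\label{prop:model}
Fix $n\ge1$ and $0<\theta<1$. Then there are a configuration, a placement with positive weights, numbers $W,T'>0$ and a solution of \eqref{eq:model} such that $b_V(0)=0$ unless $w_V<W$, and
\begin{equation}\label{eq:modeltransfer}
\sum_{w_V>nW/6}w_V^2|b_V(T')|^2>(1-\theta)\sum_Vw_V^2|b_V(0)|^2>0 .
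\end{equation}
\end{prop}

\begin{proof}
We use the construction of Section \ref{sec:design}, with $W=3/\sigma$ and $T'=T/\lambda$. The modes excited in \eqref{eq:init} have weights at most $2/\sigma<W$. By \eqref{eq:xn} we have $x_n>nW/6$.

In the time variable $\lambda t\in[0,T]$, system \eqref{eq:az} differs from \eqref{eq:chain} by terms which tend to zero uniformly as $\ell\to\infty$. This follows from Lemma \ref{lem:lock}, from \eqref{eq:small} and from $g_j^\ell\to g_j$. Here we regard the real solution of \eqref{eq:chain} as a solution of the complex system obtained from \eqref{eq:az} for $q=1$ and $\nu_j=\nu_j'=0$. By Gronwall's lemma and Lemma \ref{lem:chain}, $|a_n(T')|^2$ converges to a limit larger than $1-\theta$.

At time $T'$ the carriers of level $n$ hold the energy $\eta^2x_n|a_n(T')|^2$. Initially the cascade holds the energy
\[
\eta^2\Big(x_0+\sum_{j=1}^ny_j\Big)=\eta^2(x_n+n).
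\]
The pump, the driver and the reservoir have weights at most one, so they initially hold at most $S_0$. Since $\eta^2x_n\ge2/\eta$, the total initial energy equals $\eta^2x_n(1+\cO(\eta))$. Hence \eqref{eq:modeltransfer} holds for large $\ell$.
\end{proof}

We now return to the plate.

\begin{thm}[Complete transfer of energy]\label{thm:transfer}
Fix a rational $\mu>0$ and $\kappa=\pm1$, and let $R\ge1$ and $0<\theta<1$. Then there are $N,T_*,\eps_0>0$ and nonzero real data $U_0$, with spectrum in $|k|\le N$, such that the following holds. For all $0<\eps\le\eps_0$, the solution of \eqref{eq:plate} with $U(0)=\eps U_0$ is smooth on $[0,T_*\eps^{-2}]$ and satisfies
\begin{equation}\label{eq:main}
\big\|\Pi_{>RN}U(T_*\eps^{-2})\big\|_2^2\ \ge\ (1-\theta)\,\|U(0)\|_2^2 .
\end{equation}
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:model} with $n\ge6R^2$, and keep its initial values $b_V(0)$ fixed. The solution of \eqref{eq:model} on $[0,T']$ depends continuously on the weights, and all inequalities in that proposition are strict. They therefore remain true for the placement of Proposition \ref{prop:real}, if its weights are close enough to the original ones.

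With \eqref{eq:lift} we obtain an odd solution of \eqref{eq:res} on an admissible set $\Lambda$. Set $N=L\sqrt W$. Then $b_k(0)=0$ for $|k|>N$, and
\[
\sum_{|k|>RN}|k|^4|b_k(L^2T')|^2>(1-\theta)\sum_k|k|^4|b_k(0)|^2 .
\]
Let $v$ be as in Lemma \ref{lem:avg}, and take
\[
U_0=\big(2\Re v(0),\,2A\operatorname{Im}v(0)\big),\qquad T_*=\tfrac23L^2T' .
\]
The corresponding solution of \eqref{eq:psi} satisfies $\psi(t)=\eps\,\e^{-itA}v(t)+\cO(\eps^3)$ in $\Hodd^2$ up to time $T_*\eps^{-2}$. As $\e^{-itA}$ preserves the moduli of the Fourier coefficients, \eqref{eq:main} follows from \eqref{eq:norms} for small $\eps$.
\end{proof}

\begin{rem}[Optimality]
By conservation of energy, $\|U(t)\|_2^2=(1+\cO(\eps^2))\|U(0)\|_2^2$. So the fraction of the energy left in $|k|\le RN$ is at most $\theta+\cO(\eps^2)$. Furthermore, \eqref{eq:twisted} gives $\|\psi_*(t)-\psi_*(0)\|_2\le C\eps^2t$ for $t\le c\,\eps^{-2}$. For fixed $U_0$, no fixed fraction of the energy can therefore move in a time $o(\eps^{-2})$.
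\end{rem}

\subsection{Growth of Sobolev norms}\label{sec:growth}

The scaling of \eqref{eq:plate} turns the transfer of energy into an instability of the plate at rest.

\begin{thm}[Growth above the energy level]\label{thm:growth}
Fix a rational $\mu>0$, $\kappa=\pm1$ and $s>2$. Then for every $\delta>0$ there are a smooth solution of \eqref{eq:plate} and a time $t>0$ such that
\[
\|U(0)\|_s<\delta\qquad\text{and}\qquad\|U(t)\|_s>\delta^{-1}.
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:transfer} with $\theta=\frac34$ and $R^{s-2}>4\delta^{-2}$. For all $\eps\le\eps_0$,
\[
\|U(T_*\eps^{-2})\|_s\ge\tfrac12(RN)^{s-2}\|U(0)\|_2\ge\tfrac12R^{s-2}\|U(0)\|_s .
\]
For an integer $m\ge1$, the function $m^2u(m^2t,mx)$ is again an odd periodic solution of \eqref{eq:plate}. This rescaling multiplies $\|U\|_s$ by $m^{s+2}$. Choose $m$ so large that the equation $\eps\,m^{s+2}\|U_0\|_s=\delta/2$ has a solution $\eps\le\eps_0$. The rescaled solution starts at size $\delta/2$ and reaches at least the size $\frac14R^{s-2}\delta>\delta^{-1}$.
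\end{proof}

For $s=2$ the statement is false, by conservation of energy. As in \cite{GG22} for NLS, irrational aspect ratios can be reached from the rational ones.

\begin{cor}[Generic rectangles]\label{cor:generic}
The values of $\mu$ for which the conclusion of Theorem \ref{thm:growth} holds for all $s>2$ form a residual subset of $(0,\infty)$.
\end{cor}

\begin{proof}
Let $G_j$ be the set of all $\mu$ for which the conclusion holds with $\delta=1/j$ for every $s\in[2+1/j,\,2+j]$. This set contains the positive rationals. Map $\Omega$ to the square, so that $A=-\partial_1^2-\mu\partial_2^2$. The group $\e^{-itA}$ is strongly continuous in $(t,\mu)$. By Duhamel's formula and Gronwall's lemma, a smooth solution on a compact time interval thus depends continuously on $\mu$ in every Sobolev norm. The two strict inequalities therefore persist under small changes of $(s,\mu)$. By compactness of the range of $s$, the set $G_j$ is open. Every $\mu\in\bigcap_jG_j$ has the required property.
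\end{proof}

\begin{rem}[Periodic boundary conditions]\label{rem:torus}
For $\mu=1$ our solutions solve $\partial_{tt}u+\Delta^2u\pm u^3=0$ on the square torus $\mathbb T^2$. They also solve it on $\mathbb T^d$, $d\ge3$, as functions of two variables. Theorems \ref{thm:transfer} and \ref{thm:growth} therefore hold in particular for the beam equation considered in \cite{GGMP}.
\end{rem}

\end{document}
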